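\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[shortlabels]{enumitem}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\zb}{\overline{\zeta}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{The Beltrami Equation in $\C^2$ and the Uniform Newlander--Nirenberg Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider an integrable almost complex structure on the unit ball of $\C^2$ whose Beltrami matrix has norm at most $k<1$. We show that it has a holomorphic chart whose size, and whose bi-H\"older and Sobolev bounds, depend only on $k$. The number $k$ need not be small, and no derivative or modulus of continuity of the structure enters the estimates. This is the analog in two complex variables of the a priori estimate behind the measurable Riemann mapping theorem. It follows that every such structure on all of $\C^2$ is biholomorphic to the standard one, and that bounded, uniformly tamed families of complex structures on a closed symplectic four-manifold are precompact modulo diffeomorphisms.
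\end{abstract}

\section{Introduction}
Let $\mu=(\mu_{lj})$ be a smooth, complex $2\times2$ matrix on an open subset of $\C^2$, and set
\[
L_j=\frac{\partial}{\partial\overline z_j}-\sum_{l=1}^2\mu_{lj}\frac{\partial}{\partial z_l},\qquad j=1,2.
\]
Fix $k\in[0,1)$. We call $\mu$ an \emph{integrable $k$-Beltrami matrix} if:
\begin{itemize}
\item the operator norm of $\mu$ is at most $k$ at every point;
\item $[L_1,L_2]=0$.
\end{itemize}
By the first condition, $L_1,L_2$ span the $(0,1)$ vectors of an almost complex structure $J=J_\mu$. By the second condition and the Newlander--Nirenberg theorem \cite{NN}, every point has a $J$-holomorphic chart. We study two questions about these charts:
\begin{enumerate}[(i)]
\item What must one know about $\mu$ in order to have a chart of a definite size, with estimates?
\item When $\mu$ is defined on all of $\C^2$, which complex manifold does it define?
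\end{enumerate}

In one variable the answers are classical \cite{Mor,Boj,AB}. The number $k$ alone controls a bi-H\"older chart, and the Riemann surface in (ii) is $\C$. A bound on $\|\mu\|_{L^\infty}$ is invariant under dilations, so this theory applies at every scale, and it survives passage to limits.

In several variables the system $L_1f=L_2f=0$ is overdetermined. The usual proofs of its solvability dilate until $J$ is close to a constant structure. The size of the resulting chart therefore depends on the regularity of $\mu$, and nothing is learned about large scales. We show that in $\C^2$ both questions nevertheless have the same answers as in $\C$, for every $k<1$.

\subsection{Comparison with previous results}
Malgrange \cite{Mal} found the sharp regularity of Newlander--Nirenberg charts, and Hill and Taylor \cite{HT} treated rough structures, including those of class $C^s$, $s>1/2$. Our starting point is Street's quantitative theorem \cite{St}, which produces holomorphic scaling maps with constants controlled by Zygmund norms, of order greater than one, of the coefficients of the commutators. See \cite{SY} for real vector fields of lower regularity. These theorems hold in all dimensions and give smoother charts than ours. All of them, however, require bounds on a positive amount of regularity. A bound on $\|\mu\|_{L^\infty}$ gives no control of $[L_j,\overline{L_l}]$, and does not make $J$ nearly constant at any definite scale.

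Under a bound on the supremum norm of the Beltrami differential, Hodge theory has been used to deform holomorphic forms of top degree on compact K\"ahler manifolds; see Liu and Zhu \cite{LZ}. This does not produce charts. In K\"ahler geometry, uniform charts are known under curvature hypotheses, as in the work of Liu and Sz\'ekelyhidi \cite{LS}. We know of no earlier result in more than one variable which gives uniform charts from $\|\mu\|_{L^\infty}\le k<1$ alone. The sources of our methods are listed in Section \ref{S:outline}.

\section{Corollaries of the Main Result}\label{S:cor}
We write $B(x,r)$ for a Euclidean ball in $\C^2$, and $B_r=B(0,r)$. The first corollary answers question (ii).

\begin{cor}[The Global Theorem]\label{C:global}
If $\mu$ is an integrable $k$-Beltrami matrix on $\C^2$, then $(\C^2,J_\mu)$ is biholomorphic to $\C^2$.
\end{cor}

The next corollary concerns coefficients which are not smooth.

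\begin{cor}[Rough coefficients]\label{C:rough}
Let $\mu$ be a measurable matrix on $B_1$ with $|\mu|\le k$. Suppose one of the following holds:
\begin{enumerate}[(a)]
\item $\mu$ is an almost everywhere limit of integrable $k$-Beltrami matrices;
\item $\mu$ is continuous, and every point has a $C^1$ holomorphic chart for $J_\mu$.
\end{enumerate}
Then there is a bi-H\"older embedding $H\in W^{1,p}(B_r;\C^2)$ with $L_1H=L_2H=0$ almost everywhere. The numbers $r>0$ and $p>2$, and all bounds for $H$, depend only on $k$.
\end{cor}

The last corollary is a compactness theorem without curvature hypotheses. It applies, for example, to any family of uniformly equivalent K\"ahler metrics with a common K\"ahler form.

\begin{cor}[Compactness]\label{C:compact}
Let $(M,\omega)$ be a closed symplectic four-manifold with a fixed Riemannian metric. Let $J_j$ be complex structures on $M$ such that, for some $K$ and all $j$ and $v$,
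\[
|J_jv|\le K|v|,\qquad \omega(v,J_jv)\ge K^{-1}|v|^2 .
\]
Then, along a subsequence, there are a complex surface $M_\infty$ and diffeomorphisms $h_j:M_\infty\to M$ such that $h_j^*J_j$ converges in $C^\infty$ to the complex structure of $M_\infty$.
\end{cor}

\section{The Main Results}
\begin{defn}
A constant is \emph{admissible} if it can be chosen to depend only on $k$. We write $A\lesssim B$ if $A\le CB$ with $C$ admissible, and $A\approx B$ if $A\lesssim B\lesssim A$.
\end{defn}

\begin{thm}\label{T:main}
There are admissible constants $r,\lambda\in(0,1)$ and $p>2$ such that, for every integrable $k$-Beltrami matrix on $B_1$, there is a map $\Phi:B_1\to B_1$ with the following properties.
\begin{enumerate}[(i)]
\item $\Phi$ is a $C^\infty$ diffeomorphism onto an open set, $\Phi(0)=0$, and $B_r\subseteq\Phi(B_1)$.
\item $\Phi^*L_1$ and $\Phi^*L_2$ are spanned by $\partial/\partial\overline w_1$ and $\partial/\partial\overline w_2$.
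\item $|w-w'|^{1/\lambda}\lesssim|\Phi(w)-\Phi(w')|\lesssim|w-w'|^{\lambda}$ for $w,w'\in B_1$.
\item $\|\Phi\|_{W^{1,p}(B_1)}+\|\Phi^{-1}\|_{W^{1,p}(\Phi(B_1))}\lesssim1$.
\end{enumerate}
\end{thm}

The main step is a uniform Dolbeault lemma. Here and below, types of forms and the operator $\db$ refer to $J$, while all norms are Euclidean unless otherwise indicated.

\begin{thm}\label{T:dbar}
There is an admissible $r>0$ such that, for every integrable $k$-Beltrami matrix on $B_1$ and every smooth $\db$-closed $(0,1)$-form $\alpha$ on $B_1$, there is a smooth function $u$ on $B_r$ with
\[
\db u=\alpha,\qquad \|u\|_{L^2(B_r)}\lesssim\|\alpha\|_{L^2(B_1)}.
\]
\end{thm}

\subsection{Some Comments on the Assumptions}
Let $\omega$ be the standard symplectic form on $\C^2$. If $v=\xi-\mu\overline\xi$, then $Jv=i\xi+i\mu\overline\xi$ and $\omega(v,Jv)=|\xi|^2-|\mu\overline\xi|^2$. The structures $J_\mu$ with $|\mu|<1$ are exactly those tamed by $\omega$, and $|\mu|\le k$ says that $J$ is bounded and uniformly tamed.

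Products of one-dimensional examples show that no uniform estimate holds for $k=1$, and that one cannot take $\lambda=1$ when $k>0$. Our proof uses real dimension four in an essential way, and we make no claim about $\C^n$ for $n\geq3$. We also do not give an intrinsic description of the limits in Corollary \ref{C:rough}(a).

\subsection{Proof Outline}\label{S:outline}
We first construct plurisubharmonic functions with uniform bounds, and a Stein domain of definite size (Section \ref{S:psh}). H\"ormander's method then solves $\db$ uniformly for forms with values in the canonical bundle. It does not do so for functions, because we have no bound on the curvature of that bundle. This is the main difficulty.

By duality, Theorem \ref{T:dbar} amounts to a quantitative Hartogs theorem for $(2,0)$-forms. We prove it in Section \ref{S:hartogs}. A foliation by holomorphic curves gives the estimate outside a thin tube around one leaf, and discs crossing the tube give it inside. In Section \ref{S:proofs} we use Theorem \ref{T:dbar} to show that any limit of our structures is a normal surface which is a topological manifold. Such a surface is smooth, by Mumford's theorem \cite{Mum}, and its coordinates can be lifted.

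Several ingredients are borrowed. The estimates for self-dual forms are those of Donaldson and Sullivan \cite{DSu}. Lemma \ref{L:dom} is a local, quantitative version of the duality arguments of Harvey and Lawson \cite{HL} and Lamari \cite{Lam}; see also \cite{Buc}, and \cite{OA} for the almost complex setting. The foliation is Gromov's \cite{Gro}, and we control its holonomy as in the theory of holomorphic motions \cite{BR}. Our discs are built by the fixed point method of Sukhov and Tumanov \cite{ST}. The last step uses H\"ormander's Koszul complex \cite{Ho2} and follows the general scheme of Donaldson and Sun \cite{DS}.

\section{Notation}
The letters $c,C$ denote positive admissible constants, which may change from line to line; any further dependence is indicated. We fix an admissible $p\in(2,3)$, so close to $2$ that the $L^p$ estimates quoted below hold, and define $p_*<2$ by $1/p_*=1/p+1/4$. The constant $\epsilon_0>0$ is admissible, and is decreased finitely many times. We write $\D_r$ for the disc of radius $r$ in $\C$, $\D=\D_1$, and $N_\epsilon(E)$ for the $\epsilon$-neighborhood of a set $E$.

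From Section \ref{S:ell} on, $\mu$ is smooth on $\C^2$, is supported in $B_2$, satisfies $|\mu|\le k$, and is integrable near $\overline B_1$. A dilation and a cutoff reduce the theorems to this case. In the same way, \emph{a result stated for $B_1$ applies to any smaller ball after rescaling}. The $L^2$ norm of a $2$-form is unchanged by rescaling.

We normalize $dd^c=\frac i\pi\partial\db$, and abbreviate plurisubharmonic to psh. A \emph{curve} $\Sigma$ in an open subset of $B_1$ is a closed, reduced analytic subset of pure dimension one. We write $[\Sigma]$ for its current of integration; its area is comparable to $\int_\Sigma\omega$. Since $\omega$ is exact, there are no compact curves.

Set $F=\omega^{1,1}$. It is the fundamental form of a Hermitian metric comparable to the Euclidean one. Let $\Lambda^\pm$ be the self-dual and anti-self-dual $2$-forms of this metric. After complexification, $\Lambda^+=\C F\oplus\Lambda^{2,0}\oplus\Lambda^{0,2}$, while $\Lambda^-$ consists of the $(1,1)$-forms $e$ with $e\wedge F=0$. For every $(1,1)$-form $e$, we have $e\wedge F=e\wedge\omega$.

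\section{Proofs of Corollaries}
We use the following result. Let $f_n$ be injective holomorphic self-maps of a ball centered at $0\in\C^2$, with $a|w|\le|f_n(w)|\le b|w|$ for fixed $0<a\le b<1$. Then the direct limit of the system $(f_n)$ is biholomorphic to $\C^2$. Indeed, Forn{\ae}ss and Stens{\o}nes \cite{FS} identify it with the basin of a uniformly attracting sequence of automorphisms of $\C^2$, and Bera and Verma \cite{BV} prove that every such basin is biholomorphic to $\C^2$.

\begin{proof}[Proof of Corollary \ref{C:global}]
Fix a large admissible $R\geq1/r$. Theorem \ref{T:main}, rescaled, gives charts $\Phi_n$ with $B_{rR^n}\subseteq\Phi_n(B_1)\subseteq B_{R^n}$. The maps $f_n=\Phi_{n+1}^{-1}\circ\Phi_n$ are holomorphic and injective. By (iii), if $R$ is large then
\[
c|w|^{1/\lambda^2}\le|f_n(w)|\le 1/2 .
\]
Thus $f_n(B_1)$ contains a fixed ball about $0$. The Schwarz lemma gives $|f_n(w)|\le|w|/2$. Applied to $f_n^{-1}$, it gives $|f_n(w)|\geq c|w|$ on a fixed ball $B_\delta$. By (iii) the sets $\Phi_n(B_\delta)$ exhaust $\C^2$. Hence $(\C^2,J)$ is the direct limit of the maps $f_n|_{B_\delta}$.
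\end{proof}

\begin{proof}[Proof of Corollary \ref{C:rough}]
In case (a), let $\Phi_j$ be the charts of the approximating structures. A subsequence of $\Phi_j^{-1}|_{B_r}$ converges uniformly, and weakly in $W^{1,p}$. The estimates and the equations pass to the limit. In case (b), the given charts make $B_1$ into a complex manifold $M$, and the identity $B_1\to M$ is a $C^1$ diffeomorphism. Approximate it in $C^1(\overline B_{1/2})$ by smooth embeddings, and pull back the complex structure of $M$. This reduces (b) to (a), on $B_{1/2}$ and with $(1+k)/2$ in place of $k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:compact}]
In a finite Darboux atlas, the $J_j$ are given by integrable $k$-Beltrami matrices for a fixed $k<1$. Theorem \ref{T:main} provides finitely many uniformly bi-H\"older charts $\Phi_{a,j}:B_1\to M$ for $J_j$, such that the images of $B_{1/2}$ cover $M$. Along a subsequence they converge uniformly to topological embeddings $\Phi_a$. The transition maps are holomorphic, so they converge in $C^\infty$ on compact sets. The $\Phi_a$ therefore define a complex surface $M_\infty$.

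The holomorphic maps $\Phi_{a,j}\circ\Phi_a^{-1}$ differ on overlaps by maps which tend smoothly to the identity. Patch them with a partition of unity, as in the proof of the Cheeger--Gromov convergence theorem \cite[\S11.3]{Pet}. We obtain local diffeomorphisms $h_j$ for which $h_j^*J_j$ converges smoothly. They tend uniformly to a homeomorphism, so they are diffeomorphisms for large $j$.
\end{proof}

\section{Elliptic Estimates}\label{S:ell}
\subsection{Functions}\label{S:scalar}
Because $d\omega=0$, for $\chi\in C_0^\infty(B_1)$ we have
\[
\int\chi\,dd^cu\wedge\omega=-\sE(\chi,u),\qquad \sE(\chi,u):=\int d\chi\wedge d^cu\wedge\omega .
\]
The form $\sE$ is not symmetric, but it has bounded, uniformly elliptic coefficients with admissible constants. Holomorphic and pluriharmonic functions are solutions, and psh functions are subsolutions. We use the following standard facts for $\sE$ and for its transpose; they are applied to unbounded psh functions by truncation.

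First, we have the De Giorgi--Moser theory \cite[Ch.~8]{GT}. A subsolution, with right-hand side in $L^p$, is locally bounded above in terms of its $L^1$ norm and that right-hand side. Bounded solutions satisfy interior H\"older estimates. For $u\le0$ psh on $B(x,8t)$,
\begin{equation}\label{E:moser}
t^{-4}\int_{B(x,t)}|u|\lesssim\inf_{B(x,t)}|u|,\qquad \int_{B(x,t)}|\nabla\log(1-u)|^2\lesssim t^2 .
\end{equation}
Second, we have Meyers' estimates \cite{Mey}. Bounded solutions satisfy interior $W^{1,p}$ estimates, and the solution of the Dirichlet problem on $B_1$ with right-hand side $g$ has $W^{1,p}$ norm $\lesssim\|g\|_{L^2}$. Third, by \cite{GW} the Green function of $B_1$ satisfies
\begin{equation}\label{E:green}
0\le G(x,y)\lesssim|x-y|^{-2},\qquad \|G(\cdot,y)\|_{W^{1,1}}\lesssim1,\qquad G(x,y)\gtrsim|x-y|^{-2}\ \text{ for }x,y\in B_{1/8}.
\end{equation}

\subsection{Two-forms}
\begin{lemma}\label{L:hodge}
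Fix a sign $\pm$.
\begin{enumerate}[(a)]
\item For each smooth, compactly supported $2$-form $T$ on $\C^2$ there is a smooth section $\sigma$ of $\Lambda^\pm$, real if $T$ is real, such that $d(T+\sigma)=0$, $\|\sigma\|_{L^2}\lesssim\|T\|_{L^2}$, and $\int(T+\sigma)^2=0$.
\item There is a linear operator $P$ with $Pd\beta=\beta$ for all smooth, compactly supported sections $\beta$ of $\Lambda^\pm$. It has admissible bounds $\dot H^{-1}\to L^2$, $L^{4/3}\to L^2$, and $L^{p_*}\to L^p$.
\end{enumerate}
\end{lemma}
\begin{proof}
We treat $\Lambda^+$; the other case is symmetric. Write $\alpha^\pm$ for the components of a $2$-form in the Euclidean spaces $\Lambda_0^\pm$. For $\xi\ne0$, the space $\xi\wedge\Lambda^1$ is three-dimensional and isotropic for the wedge product, so it is the graph of an isometry $\Lambda_0^+\to\Lambda_0^-$. Hence $\alpha\in L^2$ is closed if and only if $\alpha^-=S\alpha^+$, where $S$ is a unitary Calder\'on--Zygmund operator. In particular $\int\alpha^2=0$ for such $\alpha$.

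The wedge product is uniformly positive on $\Lambda^+$, so $\Lambda^+$ is the graph of a bundle map $m:\Lambda_0^+\to\Lambda_0^-$ with $|m|\le1-c$. By interpolation, $\|S^{-1}\|_{L^p\to L^p}\to1$ as $p\to2$. Thus one Neumann series inverts $S-m$ on both $L^2$ and $L^p$. For $\sigma\in L^2(\Lambda^+)$, the form $T+\sigma$ is closed exactly when
\[
\sigma^+=(S-m)^{-1}(T^--ST^+).
\]
This gives (a), with smoothness by elliptic regularity. To define $P\gamma$, apply the same formula to $T=-d^*\Delta^{-1}\gamma$, where $\Delta$ is the Euclidean Hodge Laplacian. The bounds follow from the Sobolev inequality.
\end{proof}

\begin{lemma}\label{L:RH}
Let $0<\theta\le2$, and let $\tau$ be a smooth section of $\Lambda^+$ or of $\Lambda^-$ on $B_1$.
\begin{enumerate}[(a)]
\item If $\eta$ is a $1$-form with $\|\eta\|_{L^4}\le\epsilon_0$, then
$\|\tau\|_{L^p(B_{1/2})}\le C_\theta\big(\|\tau\|_{L^\theta(B_1)}+\|d\tau+\eta\wedge\tau\|_{L^2(B_1)}\big)$.
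\item If $d\tau=0$, then $\|\tau\|_{L^p(B_{1/2})}\lesssim\|\tau\|_{H^{-4}(B_1)}$.
\item If $s_1,s_2,\ldots$ are holomorphic $2$-forms which are orthonormal in $L^2(B_1)$, then $\sum_n\|s_n\|^2_{L^2(B_{1/2})}\lesssim1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\chi$ be a cutoff function between two concentric balls. Apply Lemma \ref{L:hodge}(b) to $\chi\tau$, and absorb the term $\|\eta\wedge\chi\tau\|_{p_*}\lesssim\epsilon_0\|\chi\tau\|_p$. This gives
\[
\|\chi\tau\|_p\lesssim\|d\chi\wedge\tau\|_{p_*}+\|\chi(d\tau+\eta\wedge\tau)\|_{p_*}.
\]
Interpolate between $L^\theta$ and $L^p$, and absorb by the usual iteration over radii \cite[Lemma 6.1]{Giu}. This proves (a). If $d\tau=0$, then
\begin{equation}\label{E:cacc}
\|\chi\tau\|_2\lesssim\|d\chi\wedge\tau\|_{H^{-1}}\le\|d\chi\wedge\tau\|_2^{3/4}\|d\chi\wedge\tau\|_{H^{-4}}^{1/4},
\end{equation}
and the same iteration, together with (a), gives (b). On a ball in $\R^4$, the inclusion $L^2\to H^{-1}$ has singular values $O(n^{-1/4})$. By \eqref{E:cacc}, so does the restriction of holomorphic $2$-forms to a smaller ball. A product of three such restrictions is Hilbert--Schmidt, which is (c).
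\end{proof}

\section{Holomorphic Discs and Spheres}
A map $u$ from a plane domain to $\C^2$ is $J$-holomorphic when $u_{\zb}=-\mu(u)\overline{u_\zeta}$. We use two classical estimates. The first is Bojarski's \cite{Boj}, whose proof applies to vector-valued maps: if $u\in W^{1,2}(\D_2;\C^2)$ and $|u_{\zb}|\le k|u_\zeta|$, then
\begin{equation}\label{E:boj}
\|u\|_{C^{1-2/p}(\D)}\lesssim\|u\|_{W^{1,p}(\D)}\lesssim\|u\|_{L^2(\D_2)}.
\end{equation}
The second is monotonicity \cite[\S4.3]{Sik}, which uses only the taming constants and the isoperimetric inequality: a $J$-holomorphic curve through $x$, with no boundary in $B(x,t)$, has area $\gtrsim t^2$ there. Consequently, if $\Sigma$ is a curve in $B_1$ of area at most $A$, then
\begin{equation}\label{E:tube}
|N_\epsilon(\Sigma)\cap B_{1/2}|\lesssim A\epsilon^2,\qquad 0<\epsilon<1/8 .
\end{equation}

\begin{lemma}\label{L:disc}
There is an admissible $\zeta_1\in(0,1)$ such that, for all $x,y\in\C^2$, there is a $J$-holomorphic map $v:\D\to\C^2$ with $v(0)=x$, $v(\zeta_1)=y$, and $\|v-x\|_{W^{1,p}(\D)}\lesssim|y-x|$.
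\end{lemma}
\begin{proof}
Let $Q\subset\C$ be the open disc with diameter $[0,1]$. Given $v\in C(\overline Q;\C^2)$, define an even matrix function $A$ on $\C/2\mathbb Z$ by $A(\pm\zeta)=-\mu(v(\zeta))$ for $\zeta\in Q$, and $A=0$ elsewhere. Let $T$ be convolution on this cylinder with $\frac12\cot(\pi\zeta/2)$. For compactly supported $g\in L^2$ we have $(Tg)_{\zb}=g$ and $\|(Tg)_\zeta\|_2=\|g\|_2$. So for each $b\in\C^2$, the equation
\[
g=A\,\overline{(b+(Tg)_\zeta)}
\]
has a unique solution, which is even and satisfies $\|g\|_2\lesssim|b|$. Put $U_b=b\zeta+Tg$. It is real-linear in $b$ and solves $U_{\zb}=A\overline{U_\zeta}$ on $\C$. By \eqref{E:boj}, $\|U_b\|_{W^{1,p}(\D_2)}\lesssim|b|$.

Since $Tg$ is odd and $2$-periodic, $U_b(0)=0$ and $U_b(1)=b$. Hence, for a small admissible $\epsilon$, the map $b\mapsto U_b(1-\epsilon)-U_b(\epsilon)$ is within $1/2$ of the identity. Choose the $b$ which it sends to $y-x$, and set $\mathcal Tv=x+U_b-U_b(\epsilon)$.

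The map $\mathcal T$ has relatively compact range in $C(\overline Q;\C^2)$. It is continuous, because $g$ depends continuously on $A\in L^\infty$. By Schauder's theorem it has a fixed point. This is a $W^{1,p}$, and hence smooth, $J$-holomorphic map on $Q$ with $v(\epsilon)=x$ and $v(1-\epsilon)=y$. Compose it with a M\"obius map $\D\to Q$.
\end{proof}

Extend $J$ by the standard structure to $\mathbb P^1\times\mathbb P^1$. Give both factors the same area form, standard on $\D_2$ and of total area $a$. The product form tames $J$ uniformly. By Gromov's theorem (\cite[2.4.A]{Gro}, \cite[\S9.4]{MS}), the $J$-holomorphic spheres homologous to $\mathbb P^1\times\{pt\}$ are embedded, and are the fibers of a smooth fibration over $S^2$. We call them \emph{leaves}. By positivity of intersections, each leaf meets each of the spheres $\{z_1=3\}$, $\{z_1=4\}$, $\{z_1=\infty\}$ exactly once. We parametrize it by the $J$-holomorphic map $u$ on $\mathbb P^1$ which sends $0,1,\infty$ to these three points.

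\begin{lemma}\label{L:equi}
The maps $u$ have a common modulus of continuity, depending only on $k$.
\end{lemma}
\begin{proof}
Their energies are $\lesssim1$. By the Courant--Lebesgue lemma, around any point there is a circle of radius between $t$ and $\sqrt t$ whose image has length at most $\ell=C|\log t|^{-1/2}$. This loop bounds a disc of symplectic area $O(\ell^2)$. The symplectic areas of the two sides of the circle are thus within $O(\ell^2)$ of $a\mathbb Z$. They are positive and have sum $a$, so one of them is $O(\ell^2)$. By monotonicity, the image of that side has diameter $O(\ell)$. For small $t$ it must be the inner side, since the outer side contains two of the points $0,1,\infty$.
\end{proof}

The next lemma is only qualitative.

\begin{lemma}\label{L:qual}
There is a smooth strictly psh function near $\overline B_{1/2}$.
\end{lemma}
\begin{proof}
If not, the Hahn--Banach theorem gives a nonzero, positive, $dd^c$-closed $(1,1)$-current $T$ with support $Z\subseteq\overline B_{1/2}$; see \cite[Proposition 2.1]{Sib}. Some leaves miss $Z$, so there is a leaf $L$ which meets $Z$ and is a limit of leaves $L'$ which do not.

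A neighborhood of the open Riemann surface $L\cap B_1$ is biholomorphic to a neighborhood of the zero section of its normal bundle \cite{Siu}, and that bundle is trivial. Choose an open set $\Sigma\Subset L\cap B_1$ containing $L\cap Z$. Then choose a product neighborhood $\overline\Sigma\times\overline\D_\epsilon$, with coordinates $(\zeta,w)$, such that $Z$ misses $\partial\Sigma\times\overline\D_\epsilon$. Fix a smooth strictly psh function $\psi$ near this product.

When $L'$ is close to $L$, it contains the graph of a small holomorphic function $g$ on $\overline\Sigma$. The function $h=\psi-\log|w-g(\zeta)|$ is smooth and strictly psh near the part of $Z$ in the product. If $g$ is small enough, $h$ is larger on $L\cap Z$ than anywhere on $Z\cap\{|w|=\epsilon\}$. Compose $h$ with a convex increasing function which vanishes below an intermediate level and is strictly increasing above it, and extend by zero. We obtain a smooth function $\tilde h$ near $Z$ with $\langle T,dd^c\tilde h\rangle>0$, a contradiction.
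\end{proof}

\section{Plurisubharmonic Functions}\label{S:psh}
\subsection{Existence and integrability}
\begin{lemma}\label{L:dom}
For every smooth, closed, real $2$-form $\alpha$ on $B_1$ there is a function $\psi\le0$ on $B_c$ with
\[
dd^c\psi\ge\alpha^{1,1},\qquad\|\psi\|_{L^1(B_c)}\lesssim\|\alpha\|_{L^p(B_1)}.
\]
\end{lemma}
\begin{proof}
Let $t<1/4$, let $T\ge0$ be a smooth $(1,1)$-form with compact support in $B_t$, and put $N=\|dd^cT\|_\infty$. Take the self-dual $\sigma$ from Lemma \ref{L:hodge}(a), and write $\sigma^{1,1}=hF$.

On $B_{2t}$ write $\alpha=d\theta$ with $\|\theta\|_{L^2(B_{2t})}\lesssim t\|\alpha\|_{L^2(B_{2t})}$. Let $\chi$ be a cutoff function between $B_t$ and $B_{2t}$. From $\int(T+\sigma)\wedge d(\chi\theta)=0$ we get
\begin{equation}\label{E:pair}
\Big|\int T\wedge\alpha\Big|\lesssim\|\sigma\|_2\|\alpha\|_{L^2(B_{2t})}.
\end{equation}
The same argument applies to $\omega$, and gives $\int T\wedge F\lesssim t^2\|\sigma\|_2$.

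Pairing $T+\sigma$ with $dd^c\chi'$ shows that $\sE(h,\chi')=\int\chi'\,dd^cT$ for $\chi'\in C_0^\infty(B_1)$. Hence $\sup_{B_{1/2}}|h|\lesssim\|\sigma\|_2+N$. Since $\int(T+\sigma)^2=0$ and $T^2\geq0$,
\[
\|\sigma\|_2^2\approx\int\sigma^2\le-2\int hT\wedge F\lesssim t^2\|\sigma\|_2\,(\|\sigma\|_2+N).
\]
Fix a small admissible $t$. Then $\|\sigma\|_2\lesssim N$, and \eqref{E:pair} gives $\int T\wedge\alpha\le M\|dd^cT\|_\infty$ with $M\lesssim\|\alpha\|_2$.

It follows that
\[
q(g)=\inf_{T\ge0}\Big(M\|g+dd^cT\|_\infty-\int T\wedge\alpha\Big)
\]
is a sublinear functional on test forms $g$ of top degree in $B_t$, with $|q(g)|\le M\|g\|_\infty$. By the Hahn--Banach theorem there is a linear functional $\psi\le q$. It is a measure of mass at most $M$, and taking $g=-dd^cT$ shows that $dd^c\psi\geq\alpha^{1,1}$. Thus $\psi$ is locally the sum of a psh function and a smooth function. By Section \ref{S:scalar}, $\sup_{B_{t/2}}\psi\lesssim\|\alpha\|_p$. Subtract a constant.
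\end{proof}

\begin{lemma}\label{L:skoda}
Let $\phi\le0$ be psh on $B_1$, with $\|\phi\|_{L^1}\le1$. Then, for $x\in B_c$ and $0<t<c$,
\[
\int_{B(x,t)}dd^c\phi\wedge\omega\lesssim t^2\log(1/t),\qquad\int_{B_c}e^{-c\phi}\lesssim1 .
\]
\end{lemma}
\begin{proof}
Choose $y\in B_c$ with $\phi(y)\ge-C$, and let $v$ be the disc of Lemma \ref{L:disc} through $x$ and $y$. If $c$ is small, it lies in $B_1$. By H\"older continuity it maps $\D_{t^C}$ into $B(x,t)$. The two constants theorem for $\phi\circ v$ then gives
\[
\inf_{B(x,t)}|\phi|\lesssim\log(1/t).
\]
On $B(x,8t)$, the function $|\phi|$ dominates the Green potential of $dd^c\phi\wedge\omega$. The first claim now follows from the lower bound in \eqref{E:green}.

Put $\ell=\log(1-\phi)$, and let $\ell_t(x)$ be its average over $B(x,t)$. By \eqref{E:moser} and Jensen's inequality, $\ell_t\le\log(C\log(1/t))$. By \eqref{E:moser} and Poincar\'e's inequality, $\|\ell-\ell_t\|_{L^2(B_c)}\lesssim t$. Hence the subset of $B_c$ where $1-\phi>eC\log(1/t)$ has measure $\lesssim t^2$. This is the second claim.
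\end{proof}

\subsection{Curves}
\begin{lemma}\label{L:curve}
Let $\Sigma$ be a curve in $B_1$ of area at most $A$. On a ball $B_c$ of admissible radius there are a smooth function $f$, a smooth $(0,1)$-form $\eta$, and a psh function $\phi$ with the following properties. Here $C$ and $\theta>0$ depend on $k$ and $A$.
\begin{enumerate}[(a)]
\item Locally, $f$ is a reduced equation for $\Sigma$ times a nonvanishing smooth function. Moreover $\db f=f\eta$, $\db\eta=0$, and $\|\eta\|_{W^{1,p}}\le C$.
\item $\phi\le\log|f|\le0$, $\|\phi\|_{L^1}\le C$, and $dd^c\phi\ge[\Sigma]$.
\item $-C\dist(x,\Sigma)^{-2}\le\log|f(x)|\le c\log\dist(x,\Sigma)+C$.
\item $\int|f|^{-\theta}\le C$, and $\Sigma\cap B(x,t)$ has area at most $Ct^2\log(1/t)$ for $x\in B_c$, $t<c$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $-w$ be the Green potential on $B_1$ of the measure $[\Sigma]\wedge\omega$. By \eqref{E:green} and monotonicity, $w\le0$, $\|w\|_{W^{1,1}}\le C$, and $w$ satisfies the bounds claimed for $\log|f|$ in (c).

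The $(1,1)$-current $e=[\Sigma]-dd^cw$ is closed, and $e\wedge\omega=0$. So it is anti-self-dual, and therefore smooth. Since $J$ is bounded, $\|d^cw\|_{L^1}\le C$, whence $\|e\|_{H^{-4}}\le C$. Lemma \ref{L:RH}(b) gives $\|e\|_{L^p(B_{1/2})}\le C$. Write $e=d\beta$ on $B_{1/4}$, with $\beta$ real and smooth and $\|\beta\|_{W^{1,p}}\le C$.

Now $d(d^cw+\beta)=[\Sigma]$. Thus the periods of $d^cw+\beta$ in $B_{1/4}\setminus\Sigma$ are integers, and
\[
f=\exp\Big(w+2\pi i\int(d^cw+\beta)\Big)
\]
is well defined. It satisfies (a), with $\eta=2\pi i\beta^{0,1}$; note that $\db\beta^{0,1}=e^{0,2}=0$. Let $\psi$ be given by Lemma \ref{L:dom} for $\alpha=e$. Then $\phi=w+\psi$ satisfies (b). Finally, (d) follows from (b) and Lemma \ref{L:skoda}.
\end{proof}

We write $\Gamma$ for the intersection of $B_1$ with the leaf through $0$, and $f_\Gamma,\eta_\Gamma,\phi_\Gamma$ for the objects attached to it by Lemma \ref{L:curve}. Their bounds are admissible, and
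\begin{equation}\label{E:well}
\phi_\Gamma(x)\le c\log|x|+C.
\end{equation}

\subsection{A Stein domain of definite size}
\begin{lemma}\label{L:stein}
There is a Stein open set $\Omega$ with $B_c\subseteq\Omega\subseteq B_1$.
\end{lemma}
\begin{proof}
Fix an admissible $t<1/4$, so small that the discs of Lemma \ref{L:disc} joining points of $\overline B_t$ lie well inside the domain of $\phi_\Gamma$. Pick $y\in B_t$ with $\phi_\Gamma(y)\ge-C$, and put $N=\{\phi_\Gamma<-M\}$, with $M$ large. The set $N$ may reach $\partial B_t$; we cut it there with small curves.

For $x\in N\cap\partial B_t$, let $v$ be the disc with $v(0)=x$ and $v(\zeta_1)=y$. There is an admissible $\epsilon<\zeta_1/2$ with $v(\D_\epsilon)\subseteq B(x,t/2)$. Let $V$ be the component of $0$ in $v^{-1}(N)$. If $V\not\subseteq\D_\epsilon$, then $\phi_\Gamma\circ v<-M$ on a path from $0$ to $\partial\D_\epsilon$. By Beurling's projection theorem, this path has harmonic measure $\gtrsim1$ at $\zeta_1$, and so $\phi_\Gamma(y)\le-cM$. Fix an admissible $M$ for which this is impossible.

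Then $V\subseteq\D_\epsilon$, and $v:V\to N$ is proper and nonconstant. Hence $\Sigma_x=v(V)$ is a curve in $N$, which contains $x$ and misses $B_{t/2}$. Let $\Omega$ be the component of $0$ in $N\setminus\overline{\bigcup_x\Sigma_x}$. It misses $\partial B_t$, and by \eqref{E:well} it contains a ball $B_c$.

Each $N\setminus\Sigma_x$ is locally pseudoconvex near $\overline B_t$. So is the interior of their intersection, and therefore so is $\Omega$. By Elencwajg's theorem \cite{El}, a relatively compact, locally pseudoconvex open subset of a manifold with a continuous strictly psh function is Stein. Lemma \ref{L:qual} completes the proof.
\end{proof}

\subsection{The $\db$ equation for $(2,0)$-forms}\label{S:horm}
\begin{defn}
A smooth $(0,1)$-form $\eta$ on $B_1$ is \emph{small} if $\db\eta=0$ and $\|\eta\|_{L^4}+\|\nabla\eta\|_{L^p}\le\epsilon_0$. We write $\db_\eta=\db+\eta\wedge{}$.
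\end{defn}

Smallness is preserved when we restrict to a smaller ball and rescale. Because $p>2$, a $\db$-closed form with a given $W^{1,p}$ bound becomes small in this way on all sufficiently small balls. If $\db f=f\eta$, then $\db(f\tau)=f\db_\eta\tau$.

Let $\eta$ be small. The form $e=\frac i\pi d(\eta-\overline\eta)$ is closed, real, and of type $(1,1)$. Lemma \ref{L:dom} gives $\psi,\psi'\le0$ on $B_c$, with $L^1$ norms $\lesssim\epsilon_0$, such that
\[
dd^c\psi\ge\epsilon_0F-e,\qquad dd^c\psi'\ge\epsilon_0F+e .
\]
The sum $\psi+\psi'$ is psh and is at most $\psi$. Let $m$ be the exponent conjugate to $p/2$. If $\epsilon_0$ is small, Lemma \ref{L:skoda} gives
\begin{equation}\label{E:weight}
\int_{B_c}e^{-2m\psi}\lesssim1.
\end{equation}

By Lemma \ref{L:stein}, rescaled, this ball contains a Stein domain $\Omega$ which contains a ball about $0$ of admissible radius. After shrinking $\Omega$ slightly, we may replace $\psi$, $\psi'$, and $\phi_\Gamma$ by smooth decreasing approximations, and subtract a constant to keep them negative. This costs at most a factor $1/2$ in the terms $\epsilon_0F$. We assume it has been done.

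Write $\eta=\db a$ on $\Omega$. Then $\db_\eta=e^{-a}\db e^a$ and $dd^c(2\operatorname{Re}a)=e$. Let $b:\Omega\to[0,1]$ be smooth and psh, and put $\Theta=F+dd^cb$. We apply the H\"ormander--Demailly estimate for $(2,1)$-forms \cite{Ho1,Dem}, with the weight $2\operatorname{Re}a+\psi+b$, whose curvature is $\gtrsim\Theta$. For each smooth $(2,1)$-form $\gamma$ with $\db_\eta\gamma=0$, it gives a smooth $(2,0)$-form $q$ with
\begin{equation}\label{E:horm}
\db_\eta q=\gamma,\qquad\int_\Omega|q|^2\lesssim\int_\Omega|\gamma|_\Theta^2\,e^{-\psi}\,dV_\Theta .
\end{equation}
Recall that $|\gamma|_\Theta^2dV_\Theta$ decreases as $\Theta$ increases. If $\gamma=\db\chi\wedge\tau$, it is a constant multiple of $|\db\chi|^2_\Theta\,\tau\wedge\overline\tau$. Taking $b=0$ and using \eqref{E:weight} and H\"older's inequality, we obtain the following.

\begin{lemma}\label{L:solve}
There is an admissible $c_1>0$ with this property. If $\eta$ is small and $\gamma$ is a smooth $\db_\eta$-closed $(2,1)$-form on $B_1$, then $\gamma=\db_\eta q$ on $B_{c_1}$, where $\|q\|_{L^2(B_{c_1})}\lesssim\|\gamma\|_{L^p(B_1)}$.
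\end{lemma}

\section{A Hartogs Theorem for Two-Forms}\label{S:hartogs}
\subsection{An estimate along the leaves}
\begin{lemma}\label{L:leaf}
There is an admissible $\rho>0$ such that for every $\epsilon>0$ there is $\delta=\delta(k,\epsilon)>0$ with the following property. If $\eta$ is small, and $\tau$ is a smooth $(2,0)$-form on $B_1\setminus\overline B_{\delta/2}$ which vanishes outside $B_\rho$, then
\[
\|\tau\|_{L^2(B_1\setminus N_\epsilon(\Gamma))}\lesssim\|\db_\eta\tau\|_{L^2(B_1\setminus B_\delta)} .
\]
The implicit constant does not depend on $\epsilon$.
\end{lemma}
\begin{proof}
Choose $\rho$ so that Lemma \ref{L:curve} holds on $B_{4\rho}$. Let $L$ be a leaf which does not contain $0$, let $u$ be its parametrization, and put $E=u^{-1}(\overline B_\rho)$. By Lemma \ref{L:equi}, $E\subseteq\D_C$, and $u(N_{4\kappa}(E))\subseteq B_{2\rho}$ for an admissible $\kappa>0$. Put $V=N_{3\kappa}(E)$, and let $U$ be a component of $N_\kappa(E)$. Any two points of $U$ are joined by a chain of boundedly many discs of radius $\kappa$ whose doubles lie in $V$. So positive harmonic functions on $V$ satisfy Harnack's inequality on $U$, with an admissible constant.

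\emph{Step 1: a trace inequality.} Fix $a\in(4-p,2)$. For a smooth $1$-form $\beta$ and $x\in B_{2\rho}$, the Sobolev representation formula and H\"older's inequality give
\[
|\beta(x)|^p\lesssim\int_{B_{3\rho}}(|\beta|+|\nabla\beta|)^p(y)\,|x-y|^{-a}\,dy .
\]
Integrate over $L$, using Lemma \ref{L:curve}(d) for $L\cap B_1$. This gives $\int_V|\beta\circ u|^p|\nabla u|^2\lesssim\|\beta\|^p_{W^{1,p}}$. By \eqref{E:boj}, $\|\nabla u\|_{L^p(V)}\lesssim1$. H\"older's inequality yields
\begin{equation}\label{E:trace}
\|u^*\beta\|_{L^{q}(V)}\lesssim\|\beta\|_{W^{1,p}(B_{3\rho})},\qquad\frac1q=\frac2p\Big(1-\frac1p\Big)<\frac12 .
\end{equation}

\emph{Step 2: pieces which pass near the origin stay near $\Gamma$.} Distinct leaves are disjoint, so $f_\Gamma\circ u$ has no zeros in $V$. It satisfies $\db(f_\Gamma\circ u)=(f_\Gamma\circ u)u^*\eta_\Gamma$. By \eqref{E:trace}, the Cauchy transform of $1_Vu^*\eta_\Gamma$ is bounded. Hence $-\log|f_\Gamma\circ u|$ differs by $O(1)$ from a positive harmonic function on $V$. If $u(U)$ meets $\overline B_\delta$, then Lemma \ref{L:curve}(c) and Harnack's inequality give $\log|f_\Gamma\circ u|\le c\log\delta+C$ on $U$. By the other half of (c), we may choose $\delta(k,\epsilon)$ so that this forces $u(U)\subseteq N_\epsilon(\Gamma)$.

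\emph{Step 3: the equation along a leaf.} Let $t_1,t_2$ be real coordinates on the base of the fibration, near the point corresponding to $L$. With the right orientation there is a function $\nu$, with $\operatorname{Im}\nu>0$, such that $\vartheta=dt_1+\nu\,dt_2$ has type $(1,0)$. By integrability, $d\vartheta=d\nu\wedge dt_2$ has no $(0,2)$ part in $B_1$. This says that $\nu$ is holomorphic along the leaves.

Write $\tau=\alpha\wedge\vartheta$, with $\alpha$ of type $(1,0)$. Since $\alpha\wedge d\nu$ vanishes on leaves,
\[
\db_\eta\tau\wedge\overline\vartheta=(d\alpha+\eta\wedge\alpha)\wedge\vartheta\wedge\overline\vartheta .
\]
Set $u^*\alpha=g\,d\zeta$, $u^*\eta=b\,d\zb$, and $R=g_{\zb}+bg$. We have $i\vartheta\wedge\overline\vartheta=2\operatorname{Im}\nu\,dt_1\wedge dt_2$. Thus, with respect to the product of Lebesgue measure in $\zeta$ with $dt_1dt_2$,
\begin{equation}\label{E:dens}
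|\tau|^2dV\ \text{ has density }\approx\operatorname{Im}\nu\,|g|^2,\qquad
|\db_\eta\tau|^2dV\ \text{ has density }\gtrsim\operatorname{Im}\nu\,\frac{|R|^2}{|\nabla u|^2}.
\end{equation}
Both expressions are invariant under the action of $SL_2(\R)$ on $(t_1,t_2)$. To compare their integrals over $U$, we may therefore assume that $\nu=i$ at a point of $U$. By Harnack's inequality, $\operatorname{Im}\nu\approx1$ on $U$.

\emph{Step 4: the estimate.} Suppose $u(U)$ misses $\overline B_\delta$. Then $g$ is smooth and compactly supported in $U$. Let $\Psi$ be the Cauchy transform of $1_U\overline g$, so that $\|\Psi\|_{W^{1,2}(\D_{2C})}\lesssim\|g\|_{L^2(U)}$. Integrating by parts,
\[
\int_U|g|^2=-\int_UR\Psi+\int_Ubg\Psi .
\]
By \eqref{E:trace} and the Sobolev inequality, the last term is $O(\epsilon_0\int_U|g|^2)$, and can be absorbed. Also $\int_U|\Psi|^2|\nabla u|^2\lesssim\int_U|g|^2$, because $\nabla u\in L^p$. The Cauchy--Schwarz inequality gives
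\[
\int_U|g|^2\lesssim\int_U|R|^2|\nabla u|^{-2}.
\]
Sum over these components $U$ and integrate over the leaves, using \eqref{E:dens}. By Step 2, the omitted components lie in $N_\epsilon(\Gamma)$.
\end{proof}

We decrease $c_1$ so that $c_1\le\rho$. In the rest of the section we consider sequences of structures $J_j$, all with the same $k$. An object with index $j$ refers to $J_j$.

\subsection{Removing a point}
\begin{lemma}\label{L:point}
Let $\eta_j$ be small, and let $\tau_j$ be smooth $(2,0)$-forms on $B_1\setminus\overline B_{\delta_j}$, where $\delta_j\to0$. Suppose that, in $L^2_{\rm loc}(B_1\setminus\{0\})$, the $\tau_j$ are bounded and $\db_{\eta_j}\tau_j\to0$. Then, along a subsequence, there are $(2,0)$-forms $q_j$ on $B_c$ with $\db_{\eta_j}q_j=0$ and
\[
\tau_j-q_j\to0\quad\text{in }L^p_{\rm loc}(B_c\setminus\{0\}).
\]
\end{lemma}
\begin{proof}
In this proof, constants may depend on the sequence, but not on $j$ or on the parameters $\epsilon,t,M$ below. Let $\chi\in C_0^\infty(B_\rho)$ equal $1$ on $B_{\rho/2}$.

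By Lemma \ref{L:leaf}, $\limsup_j\|\chi\tau_j\|_{L^2(B_1\setminus N_\epsilon(\Gamma_j))}\le C$ for each $\epsilon$. By Lemma \ref{L:RH}(a), the $\tau_j$ are bounded in $L^p_{\rm loc}(B_1\setminus\{0\})$. Using \eqref{E:tube} and letting $\epsilon\to0$, we find
\[
\limsup_j\|\chi\tau_j\|_{L^2(B_1\setminus B_t)}\le C\qquad\text{for every }t>0.
\]
Pass to a subsequence along which $a(t)=\lim_j\|\tau_j\|_{L^2(B_{2t}\setminus B_t)}$ exists for all small dyadic $t$. These numbers are square summable, so $a(t)\to0$ as $t\to0$.

Let $\chi_t$ vanish on $B_t$ and equal $1$ outside $B_{2t}$, with $|\nabla\chi_t|\lesssim1/t$. Put $\tau'=\chi_t\chi\tau_j$. Then $d\tau'+\eta_j\wedge\tau'=\gamma_1+\gamma_2$, where $\gamma_1=\db\chi_t\wedge\tau_j$. As $j\to\infty$, we have $\|\gamma_1\|_{4/3}\le Ca(t)+o(1)$ and $\|\gamma_2\|_{p_*}\le C+o(1)$. By Lemma \ref{L:hodge}(b),
\[
\tau'+P(\eta_j\wedge\tau')=P\gamma_1+P\gamma_2 .
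\]
The operator on the left is inverted by one Neumann series on both $L^2$ and $L^p$. Therefore
\begin{equation}\label{E:split}
\tau'=\tau'_1+\tau'_2,\qquad\|\tau_1'\|_2\le Ca(t)+o(1),\qquad\|\tau_2'\|_p\le C+o(1).
\end{equation}

We now cut off along the level sets of a psh function. Take $\Omega\subseteq B_{\rho/2}$, $\psi$, and $\psi'$ as in Section \ref{S:horm}, for $J_j$ and $\eta_j$. Put $\phi=\phi_{\Gamma_j}+\psi+\psi'$. It is psh, $\phi\le\psi\le0$, and $\|\phi\|_{L^1}\lesssim1$. Fix a large $M$. If $t$ is small in terms of $M$, then by \eqref{E:well} we may choose the smooth approximations so that $\phi<-2M$ on $\overline B_{2t}$.

Let $\xi=\xi_0(\phi/M)$, where $\xi_0$ is a fixed cutoff function which vanishes on $(-\infty,-2]$ and equals $1$ on $[-1,\infty)$. Apply \eqref{E:horm} with $\gamma=\db_{\eta_j}(\xi\tau_j)$ and $b=e^{\phi/M}$. On the layer $W=\{-2M\le\phi\le-M\}$ we have $dd^cb\gtrsim M^{-2}d\phi\wedge d^c\phi$, so $|\db\xi|_\Theta\lesssim1$. Also $|W|\lesssim1/M$, and $e^{-\psi}\le e^{2M}$ on the support of $\xi$. By \eqref{E:split} and \eqref{E:weight}, the solution $q$ satisfies
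\[
\int_\Omega|q|^2\le C\int_W|\tau'|^2e^{-\psi}+o(1)\le Ce^{2M}a(t)^2+CM^{-1/(2m)}+o(1).
\]
The form $q_j=\xi\tau_j-q$ is $\db_{\eta_j}$-closed on $\Omega$, and $\tau_j-q_j=(1-\xi)\tau_j+q$. The first term is supported in a set of measure $O(1/M)$. By the $L^p$ bounds, it is small in $L^2_{\rm loc}(B_c\setminus\{0\})$ when $M$ is large. Choose $M$ large, then $t$ small, then $j$ large. A diagonal argument gives convergence in $L^2_{\rm loc}$, and Lemma \ref{L:RH}(a) improves this to $L^p_{\rm loc}$.
\end{proof}

\subsection{Crossing a thin tube}
The next lemma is a maximum principle. It assumes no bound on $\sigma$ inside the tube.

\begin{lemma}\label{L:thin}
For each $A$ there is $\epsilon=\epsilon(k,A)\in(0,1/8)$ such that, for every curve $\Sigma$ in $B_1$ of area at most $A$ and every holomorphic $2$-form $\sigma$ on $B_1$,
\[
\|\sigma\|_{L^2(B_\epsilon)}\lesssim\epsilon^{-1}\|\sigma\|_{L^2(B_{1/2}\setminus N_\epsilon(\Sigma))}.
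\]
\end{lemma}
\begin{proof}
It suffices to find $\epsilon$ with the following property: for each $x\in B_\epsilon$, there is a holomorphic $2$-form $s$ on $B_{2\epsilon}$ with
\begin{equation}\label{E:claim}
s(x)=\sigma(x),\qquad\|s\|_{L^2(B_{2\epsilon})}\le\epsilon^{-1}\|\sigma\|_{L^2(B_{1/2}\setminus N_\epsilon(\Sigma))}.
\end{equation}
Indeed, $|s(x)|^2\le\|s\|^2\sum_n|s_n(x)|^2$ for an orthonormal basis of holomorphic $2$-forms on $B_{2\epsilon}$, and Lemma \ref{L:RH}(c) applies.

Suppose this fails for $J_j,\Sigma_j,\sigma_j,x_j$ and $\epsilon_j\to0$. We pass to subsequences freely, and constants may depend on the sequence. The $\Sigma_j$ converge locally in the Hausdorff sense to a closed set $\Sigma$. We have $0\in\Sigma$, for otherwise $s=\sigma_j$ would satisfy \eqref{E:claim}.

\emph{Step 1: a curve crossing $\Sigma$.} Let $\phi_j$ be the psh function attached to $\Sigma_j$ by Lemma \ref{L:curve}. By Lemma \ref{L:disc}, there are discs $v_j$ in its domain with $v_j(0)=x_j$ and $\phi_j(v_j(\zeta_1))\ge-C$. We may assume that $v_j\to v$ uniformly, and that $\phi_j\circ v_j$ converges in $L^1_{\rm loc}$ to a subharmonic function. By Lemma \ref{L:curve}(b),(c) and the H\"older continuity of $v$, this function is at most $c\log|\zeta-\zeta_0|+C$ for every $\zeta_0\in v^{-1}(\Sigma)$. Its Riesz measure thus has an atom of definite size at each such point, and so $v^{-1}(\Sigma)$ is discrete.

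Choose $t$ so that $v(\zeta)\notin\Sigma$ for $0<|\zeta|\le t$. For large $j$, the sets $v_j(\partial\D_t)$ miss a fixed ball about $0$. In that ball, $v_j(\D_t)$ defines a curve $\Delta_j$ of bounded area through $x_j$. These curves accumulate only on $\Delta=v(\overline\D_t)$, and $\Delta\cap\Sigma=\{0\}$.

Let $f_j,\eta_j$ be attached to $\Delta_j$ by Lemma \ref{L:curve}. Rescale a small fixed ball about $0$, so that all these objects are defined near $\overline B_1$ and the $\eta_j$ are small. Then $|f_j|\le1$ and $\int|f_j|^{-\theta}\le C$. Moreover, $|f_j|$ is bounded below, for large $j$, on each compact set disjoint from $\Delta$. Fix a smooth function $\chi$ on $\overline B_1\setminus\{0\}$ which equals $1$ near $\Delta\setminus\{0\}$ and vanishes near $\Sigma\setminus\{0\}$.

\emph{Step 2: minimal extensions.} Let $n_j$ be the infimum of $\|s\|_{L^2(B_{c_1})}$ over all holomorphic $2$-forms $s$ on $B_{c_1}$ which equal $\sigma_j$ at every point of $\Delta_j\cap B_{c_1}$. Since \eqref{E:claim} fails, $\sigma_j(x_j)\ne0$, and so $n_j>0$. Normalize $\sigma_j$ so that $n_j=1$. The failure of \eqref{E:claim} then says that $\sigma_j\to0$ in $L^2$ locally off $\Sigma$. By Lemma \ref{L:RH}(a), the same holds in $L^p$.

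Choose competitors $s_j$ of norm at most $2$, and put
\[
\tau_j=(s_j-\chi\sigma_j)/f_j .
\]
This is smooth on $B_{c_1}\setminus\overline B_{\delta_j}$, for some $\delta_j\to0$. The support of $d\chi$ avoids both $\Sigma$ and $\Delta$, so
\[
\db_{\eta_j}\tau_j=-\db\chi\wedge\sigma_j/f_j\to0
\]
in $L^p$, locally off $0$. By H\"older's inequality, the $\tau_j$ are bounded in $L^{\theta'}$ locally off $0$, for some $\theta'>0$. By Lemma \ref{L:RH}(a), they are bounded in $L^2_{\rm loc}(B_{c_1}\setminus\{0\})$.

Lemma \ref{L:point} now gives $\db_{\eta_j}$-closed forms $q_j$ on a fixed ball $B'$ about $0$, with $\tau_j-q_j\to0$ in $L^p_{\rm loc}(B'\setminus\{0\})$. The forms $s_j'=s_j-f_jq_j$ are holomorphic on $B'$ and equal $\sigma_j$ on $\Delta_j$. Away from $0$,
\[
s_j'=f_j(\tau_j-q_j)+\chi\sigma_j\to0 .
\]
By \eqref{E:cacc}, $s_j'\to0$ in $L^2$ near $0$ as well.

\emph{Step 3: returning to $B_{c_1}$.} Let $\chi'\in C_0^\infty(B')$ equal $1$ near $0$, and put $\tilde s_j=\chi's_j'+(1-\chi')\chi\sigma_j$. This form is smooth on $B_1$, equals $\sigma_j$ on $\Delta_j$, and tends to $0$ in $L^2$. We have $\db\tilde s_j=f_j\gamma_j$, where
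\[
\gamma_j=\db\chi'\wedge(\tau_j-q_j)+(1-\chi')\,\db\chi\wedge\sigma_j/f_j\to0\quad\text{in }L^p(B_1).
\]
The $\gamma_j$ are smooth and $\db_{\eta_j}$-closed. By Lemma \ref{L:solve}, $\gamma_j=\db_{\eta_j}u_j$ with $u_j\to0$ in $L^2(B_{c_1})$. Then $\tilde s_j-f_ju_j$ is a competitor for $n_j$ whose norm tends to $0$. This contradicts $n_j=1$.
\end{proof}

\subsection{The quantitative Hartogs theorem}
Put $S_0=B_{c_1}\setminus\overline B_{c_1/4}$.

\begin{prop}\label{P:hartogs}
There is an admissible $\delta\in(0,c_1/8)$ such that, for every smooth $(2,0)$-form $\tau$ on $B_1\setminus\overline B_\delta$, there is a holomorphic $2$-form $s$ on $B_{c_1}$ with
\[
\|\tau-s\|_{L^2(S_0)}\lesssim\|\db\tau\|_{L^p(B_1\setminus\overline B_\delta)}.
\]
\end{prop}
\begin{proof}
By \eqref{E:cacc}, the holomorphic $2$-forms on $B_{c_1}$ which are square integrable on $S_0$ form a closed subspace of $L^2(S_0)$. So if the proposition fails, there are $J_j$, $\delta_j\to0$, and $\tau_j$, such that $\|\db\tau_j\|_p\to0$ while $\tau_j$ has distance $1$ from this subspace. Let $s_j$ be the nearest point, and put $\tau_j'=\tau_j-s_j$.

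We claim that the $\tau_j'$ are bounded in $L^2_{\rm loc}(B_{c_1}\setminus\{0\})$. Multiply by a cutoff function between $B_{c_1/2}$ and $B_{c_1}$, and apply Lemma \ref{L:leaf}. For every $\epsilon>0$ this gives
\begin{equation}\label{E:off}
\limsup_j\|\tau_j'\|_{L^2(B_{c_1/2}\setminus N_\epsilon(\Gamma_j))}\lesssim1 .
\end{equation}
Let $0<|y|\le c_1/4$. Lemma \ref{L:solve}, on $B(y,|y|/2)$, shows that on a fixed ball about $y$ the form $\tau_j'$ differs from a holomorphic form by $o(1)$ in $L^2$. Apply Lemma \ref{L:thin} on that ball, with the curve $\Gamma_j$, and use \eqref{E:off}. This bounds $\tau'_j$ near $y$, and proves the claim.

By Lemma \ref{L:point}, there are holomorphic forms $s_j'$ on a fixed ball $B'\subseteq B_{c_1/4}$ about $0$, with $\tau_j'-s_j'\to0$ in $L^p_{\rm loc}(B'\setminus\{0\})$. Let $\chi\in C_0^\infty(B')$ equal $1$ near $0$, and put
\[
\tilde\tau_j=\chi(s_j+s_j')+(1-\chi)\tau_j .
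\]
This is smooth on $B_1$, and $\db\tilde\tau_j\to0$ in $L^p(B_1)$. By Lemma \ref{L:solve}, it differs from a holomorphic form on $B_{c_1}$ by $o(1)$ in $L^2$. But $\tilde\tau_j=\tau_j$ on $S_0$, a contradiction.
\end{proof}

\section{Proofs of the Main Results}\label{S:proofs}
\begin{proof}[Proof of Theorem \ref{T:dbar}]
Let $\Omega\supseteq B_t$ be the Stein domain of Lemma \ref{L:stein}, with $t$ admissible. Put $r=\delta t$, with $\delta$ as in Proposition \ref{P:hartogs}. By the Hahn--Banach theorem and elliptic regularity, it suffices to prove
\begin{equation}\label{E:dual}
\Big|\int\alpha\wedge\xi\Big|\lesssim\|\alpha\|_{L^2(B_1)}\|\db\xi\|_{L^2}
\end{equation}
for smooth $(2,1)$-forms $\xi$ with compact support in $B_r$.

For a function $h$, the form $\gamma=(dh\wedge\omega)^{2,1}$ satisfies $\int\chi\,\db\gamma=-\pi i\,\sE(h,\chi)$ for all $\chi\in C_0^\infty(B_1)$. Solving a Dirichlet problem for $h$, we thus obtain a smooth $(2,1)$-form $\gamma$ on $B_1$ with
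\[
\db\gamma=\db\xi,\qquad\|\gamma\|_{L^p}\lesssim\|\db\xi\|_{L^2}.
\]
Since $\Omega$ is Stein, $\gamma-\xi=\db\tau$ on $\Omega$ for some smooth $\tau$, with no estimate. Outside $B_r$ we have $\db\tau=\gamma$. By Proposition \ref{P:hartogs}, applied on $B_t$, we may subtract a holomorphic form from $\tau$ on $B_{c_1t}$ and arrange that $\|\tau\|_{L^2(tS_0)}\lesssim\|\gamma\|_{L^p}$.

Let $\chi\in C_0^\infty(B_{c_1t})$ equal $1$ on $B_{c_1t/2}$. As $\db\alpha=0$,
\[
\int\alpha\wedge\xi=\int\chi\alpha\wedge\gamma-\int\chi\alpha\wedge\db\tau=\int\chi\alpha\wedge\gamma-\int\db\chi\wedge\alpha\wedge\tau .
\]
This proves \eqref{E:dual}.
\end{proof}

\begin{lemma}\label{L:define}
Let $\Sigma$ be a nonempty curve in $B_1$ of area at most $A$. There is a holomorphic function $f$ on $B_c$, with zero set $\Sigma\cap B_c$, such that
\[
\exp\big(-C\dist(x,\Sigma)^{-4}\big)\le|f(x)|\le1,\qquad C=C(k,A).
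\]
\end{lemma}
\begin{proof}
Take $f,\eta$ from Lemma \ref{L:curve}, and solve $\db u=\eta$ by Theorem \ref{T:dbar}. Then $fe^{-u}$ is holomorphic. The function $\log|fe^{-u}|$ is psh, is pluriharmonic off $\Sigma$, and has bounded $L^1$ norm. The local bounds of Section \ref{S:scalar} give the result, after we shrink the ball and multiply by a constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
We claim that there is an admissible $c_0>0$ such that, for every $J$, there are $t\in[c_0,1/2]$ and an injective holomorphic map $H:(B_{2t},J)\to\C^2$ with
\begin{equation}\label{E:chart}
H(0)=0,\qquad|H|\le1,\qquad H(B_t)\supseteq B_{4c_0}.
\end{equation}
Granting this, put $\Phi(w)=H^{-1}(c_0w)$. Section \ref{S:scalar} gives H\"older and $W^{1,p}$ bounds for $H$ on $B_t$, and hence also $B_r\subseteq\Phi(B_1)$. The map $\Phi$ is defined and bounded on $B_4$, and is $J$-holomorphic on each complex line. So \eqref{E:boj} and Fubini's theorem give the corresponding bounds for $\Phi$. Thus the claim implies the theorem.

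Suppose the claim fails with $c_0=1/j$ for a structure $J_j$, for each $j$. Fix a nonprincipal ultrafilter on $\mathbb N$. All limits in $j$ are taken along it, and ``for most $j$'' means for a set of $j$ belonging to it. A uniformly bounded sequence of $J_j$-holomorphic functions on a ball $B$ is locally equicontinuous, so it has a locally uniform limit. Let $\sA(B)$ be the algebra of these limits.

\medskip
\emph{Step 1: each point is an isolated zero of two limit functions.} Lemma \ref{L:define} for $\Gamma_j$ gives $z\in\sA(B_c)$ with $z(0)=0$. By \eqref{E:tube}, $z$ does not vanish identically near $0$. Fix $y$ near $0$ with $z(y)\ne0$.

For $x$ near $0$, let $v_j$ be the discs of Lemma \ref{L:disc} through $x$ and $y$, and let $v$ be their limit. The function $z\circ v-z(x)$ is holomorphic and bounded on $\D$, and has modulus at least $|z(y)|/2$ at $\zeta_1$. By a normal families argument, it has modulus at least $\kappa$ on some circle $\partial\D_t$ with $1/4\le t\le1/2$, where $\kappa>0$ does not depend on $x$. By the continuity of $z$, the set $v(\partial\D_t)$ misses $B(x,2r_1)$, where $r_1>0$ does not depend on $x$.

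Hence, for most $j$, $v_j(\D_t)\cap B(x,r_1)$ is a curve of bounded area. Lemma \ref{L:define} gives $f_x\in\sA(B(x,cr_1))$ which vanishes at $x$, and whose zeros lie in $v(\overline\D_t)$. So $z-z(x)$ and $f_x$ have only finitely many common zeros. For a small ball $B^1$ about $0$, both functions lie in $\sA(B^1)$ for every $x\in B^1$.

\medskip
\emph{Step 2: limit functions separate points.} Let $B^2$ be a sufficiently small ball concentric with $B^1$, and let $x\ne x'$ lie in $B^2$. We find an element of $\sA(B^2)$ with different values at these points. Put $a=(a_1,a_2)=((z-z(x))^n,f_x^n)$. By H\"older continuity, we may take $n$ so large that $|a|^{-2}$ is not integrable near any zero of $a$. If $a(x')\ne0$ we are done, so assume $a(x')=0$.

Let $\chi$ equal $1$ near $x$, with support in a small ball where $x$ is the only zero of $a$. We work with $J_j$ and the functions approximating $a$, and drop the index $j$. Put $b_i=\overline a_i/|a|^2$ near the support of $d\chi$. The $(0,2)$-form
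\[
\beta=(b_1\db b_2-b_2\db b_1)\wedge\db\chi
\]
is bounded in $L^2$. By Lemma \ref{L:hodge}(a), it becomes closed when we add an anti-self-dual form, also bounded in $L^2$. The $(0,1)$ part $\theta$ of a primitive of the sum satisfies $\db\theta=\beta$, and can be taken bounded in $L^2(B^1)$.

Since $a_1b_1+a_2b_2=1$, the forms $b_1\db\chi+a_2\theta$ and $b_2\db\chi-a_1\theta$ are $\db$-closed. By Theorem \ref{T:dbar}, they equal $\db u_1$ and $\db u_2$, with $u_1,u_2$ bounded in $L^2(2B^2)$. Then $\chi-a_1u_1-a_2u_2$ is holomorphic and bounded in $L^2(2B^2)$, and so has a limit $g\in\sA(B^2)$. Passing to the limit, $\int_{B^2}|g-\chi|^2/(|a|^2+\epsilon)$ is bounded independently of $\epsilon>0$. Hence $g(x)=1$ and $g(x')=0$.

\medskip
\emph{Step 3: a normal surface.} Put $\pi=(z,f_0)$, and let $\pi_j$ be the approximating maps. Choose a ball $B^3\Subset B^2$ about $0$, in whose closure $0$ is the only zero of $\pi$. Let $P_0\subset\C^2$ be the ball about $0$ of radius $\frac12\min_{\partial B^3}|\pi|$. Set
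\[
U=B^3\cap\pi^{-1}(P_0),\qquad U_j=B^3\cap\pi_j^{-1}(P_0).
\]
For most $j$, the map $\pi_j:U_j\to P_0$ is proper. It is finite, since there are no compact curves. Its degree $d\geq1$ equals the topological degree of $\pi:U\to P_0$.

For $g=\lim g_j\in\sA(B^2)$, consider the polynomials
\[
Q_j(w,X)=\prod_{\pi_j(x)=w}(X-g_j(x)),
\]
where points are counted with multiplicity. Their coefficients are bounded holomorphic functions of $w\in P_0$. The limit $Q$ satisfies $Q(\pi,g)=0$ on $U$. By Step 2, it follows that each fiber of $\pi$ has at most $d$ points.

The local degree of $\pi$ at each point is at least $1$, by comparison with $\pi_j$. In particular $\pi$ is open. Choose a fiber with the largest possible number of points. Every nearby fiber has a point near each of these, and hence exactly one. Thus $\pi$ is injective near each point of this fiber, the local degrees there equal $1$, and the fiber has $d$ points.

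Fix $g$ which separates these $d$ points. The discriminants $R_j$ of $Q_j$ converge to the discriminant $R\not\equiv0$ of $Q$. Let $Y$ be the normalization of $\{Q=0\}\subset P_0\times\C$. It is a normal Stein surface. Write $Y^*$ and $U^*$ for the parts of $Y$ and $U$ over $\{R\ne0\}$; they are dense. Every root of $Q(w,\cdot)$ is a value of $g$ on $\pi^{-1}(w)$, so $(\pi,g)$ is a homeomorphism $U^*\to Y^*$. Let $h$ be its inverse.

Over a relatively compact open subset of $\{R\ne0\}$, match each root of $Q$ with the nearby root of $Q_j$. For most $j$ this gives a biholomorphism $h_j$ between the corresponding parts of $Y^*$ and $U_j$, and $h_j\to h$. Therefore, for each $g'\in\sA(B^2)$, the function $g'\circ h$ is holomorphic and bounded on $Y^*$, and so extends holomorphically to $Y$. Since $\sA(B^2)$ separates points and $\pi$ is proper, $h$ extends to a continuous, proper, surjective map $h:Y\to U$.

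\medskip
\emph{Step 4: functions on $Y$ can be lifted.} Let $G$ be holomorphic on $Y$, and fix a ball $B^4$ about $0$ with $8B^4\Subset U$. Multiply the discriminants by a constant, so that $|R_j|\le1$. Let $\xi_0$ be a cutoff function which equals $1$ on $(-\infty,1]$ and vanishes on $[2,\infty)$. For large $M$, put
\[
\xi_j=\xi_0\big(M^{-1}\log(1-\log|R_j\circ\pi_j|)\big).
\]
By \eqref{E:moser}, $\|\nabla\xi_j\|_{L^2(B^4)}\lesssim1/M$. For most $j$, the function $\xi_j\cdot(G\circ h_j^{-1})$ extends by zero to a smooth function on $B^4$. It is bounded independently of $j$ and $M$, and its $\db$ is $O(1/M)$ in $L^2$.

By Theorem \ref{T:dbar}, on a fixed smaller ball this function differs from a holomorphic function by $O(1/M)$ in $L^2$. Taking limits, we obtain $G_M\in\sA(B^5)$, for a ball $B^5$ about $0$ which does not depend on $G$ or $M$. The $G_M$ are uniformly bounded and equicontinuous. As $M\to\infty$, they tend to $G\circ h^{-1}$ in $L^2_{\rm loc}(U^*\cap B^5)$. Since $U^*$ is dense, they converge locally uniformly on $B^5$ to a continuous function $\widehat G$. By continuity,
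\begin{equation}\label{E:lift}
\widehat G\circ h=G\qquad\text{on }h^{-1}(B^5).
\end{equation}

\medskip
\emph{Step 5: conclusion.} Holomorphic functions separate the points of $Y$. By \eqref{E:lift}, $h$ is injective on $h^{-1}(B^5)$. Being proper and surjective, it is a homeomorphism of that set onto $B^5$. Mumford's theorem \cite{Mum} states that a normal complex surface is nonsingular wherever it is a topological manifold. Thus $Y$ is nonsingular at $h^{-1}(0)$.

Choose a holomorphic map $G:Y\to\C^2$ which is a coordinate system at this point. By \eqref{E:lift}, $\widehat G$ is injective on some closed ball $\overline B_{3t}$. By Step 4, for each $\epsilon>0$ and most $j$, there is a $J_j$-holomorphic map $H_j$ within $\epsilon$ of $\widehat G$ on $\overline B_{3t}$.

Fix a small $\epsilon$. The degree of $H_j$ on $B_{3t}$ is then $\pm1$ at every point of $H_j(B_{2t})$. The corresponding fibers are finite and have positive multiplicities, so $H_j$ is injective on $B_{2t}$. In the same way, the degree on $B_t$ shows that $H_j(B_t)$ contains a ball of fixed radius about $H_j(0)$. After a translation and a fixed dilation of the target, $H_j$ satisfies \eqref{E:chart} with a constant which does not depend on $j$. This contradicts the choice of $J_j$, and completes the proof.
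\end{proof}

\end{document}
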